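# A categorified Gopakumar–Vafa formula and the mixed Hodge polynomials of character varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** The moduli spaces of stable pairs and of stable one-dimensional sheaves on a Calabi–Yau threefold carry perverse sheaves of vanishing cycles. We prove that, near every point of the Chow variety, the direct image of the first is a symmetric algebra built from the perverse cohomology of the direct image of the second. This is the Gopakumar–Vafa formula as an isomorphism of complexes, with no restriction on the threefold or on the cycle. As an application we prove the conjecture of Hausel and Rodriguez-Villegas on the mixed Hodge polynomials of character varieties, in every rank.

## 1. Introduction

An oriented $(-1)$-shifted symplectic derived scheme $P$ carries a perverse sheaf $\mathcal P_P$ [PTVV, BBDJS]. Amorim and Ben-Bassat [AB] use its hypercohomology to linearize Lagrangian correspondences, as part of a programme to lift Donaldson–Thomas theory from numbers to vector spaces. For curves on a Calabi–Yau threefold, the main structural statement to be lifted is the Gopakumar–Vafa formula. We lift it here.

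Let $X$ be a smooth quasi-projective complex threefold with a trivialization $\Omega$ of $K_X$. Let $Sh(X)$ be the moduli space of compactly supported stable one-dimensional sheaves with $\chi=1$. Let $PT_n(X)$ be that of stable pairs $s:\mathcal O_X\to F$ with $\chi(F)=n$ [PT]. Each has a proper map $\pi$ to the monoid $\mathrm{Chow}(X)$ of effective one-cycles. Near a fibre of $\pi$ we use the *natural orientation* (Definition 2.4), whose line bundle is trivial for sheaves and is $\det R\Gamma(F)^{-1}$ for pairs. Put
$$\mathsf P_n(X)=R\pi_*\mathcal P_{PT_n(X)}[-n],\qquad 
\mathsf V_n(X)=\bigoplus_{k\ge1}{}^p\mathcal H^{n-k}(R\pi_*\mathcal P_{Sh(X)})\otimes H^*(\mathbb P^{k-1})[k-1-n].$$
We form $\mathrm{Sym}\,\mathsf V(X)$ from $\mathsf V(X)=\bigoplus_n\mathsf V_n(X)$ using direct image along addition of cycles and the Koszul sign rule. It is graded by $n$.

**Theorem 1.1.** *Let $\gamma$ be any effective one-cycle on $X$. Natural orientations exist and are unique near $\pi^{-1}(\gamma)$. For every $n$ there is an isomorphism*
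$$\mathsf P_n(X)\cong(\mathrm{Sym}\,\mathsf V(X))_n$$
*on an analytic neighbourhood of $\gamma$ in $\mathrm{Chow}(X)$.*

We do not claim that these local isomorphisms glue.

The Euler characteristics of the stalks give the numerical identity conjectured by Maulik and Toda [MT]. For reduced planar curves in sufficiently large families, the isomorphism is the Macdonald formula of [MY, MiS, MSV]. The closest earlier result is due to Zhao [Z], who proves the cohomological formula, after semisimplification, for the local plane and the local quadric. We do not use it.

Keeping the cohomological degree has a consequence that Euler characteristics cannot give. For $g\ge2$ let
$$\mathcal M_m=\Big\{\prod_{i=1}^g[A_i,B_i]=e^{2\pi\sqrt{-1}/m}\Big\}/\!\!/GL_m,\qquad e_m=\dim\mathcal M_m=2m^2(g-1)+2 .$$
Write $a,l$ for the arm and leg of a box in a partition $\mu$, and $\mathrm{Exp}$ for the plethystic exponential. Define $\mathbb H_m(z,w)$ by
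$$\sum_\mu T^{|\mu|}\prod_{\square\in\mu}\frac{(z^{2a+1}-w^{2l+1})^{2g}}{(z^{2a+2}-w^{2l})(z^{2a}-w^{2l+2})}
=\mathrm{Exp}\Big(\sum_{m\ge1}\frac{\mathbb H_m(z,w)\,T^m}{(z^2-1)(1-w^2)}\Big).\tag{1.1}$$

**Theorem 1.2.** *For all $g\ge2$ and $m\ge1$,*
$$\sum_{p,k}\dim \mathrm{Gr}^W_{2p}H^k(\mathcal M_m)\,q^pt^k=(t\sqrt q)^{e_m}\,\mathbb H_m\Big(\sqrt q,\frac{-1}{t\sqrt q}\Big).$$

This is the main conjecture of Hausel and Rodriguez-Villegas [HRV], who proved it for $m=2$ and at $t=-1$. The case $q=1$ is due to Schiffmann and Mellit [Sc, Me], and the pure part is studied in [SV]. Chuang, Diaconescu and Pan [CDP] saw that the conjecture should follow from a refined Gopakumar–Vafa formula together with $P=W$, which is now a theorem [MS2, HMMS]. We follow their proposal.

Our starting point is that a general projection $X\dashrightarrow\mathbb P^2$ is a submersion along a given curve, and $\Omega$ gives its fibres a translation structure. So near the curve, $X$ is open in a torsor under $K_{\mathbb P^2}$. The moduli spaces of $X$ then become intersections of universal Lagrangians over the cotangent bundle of the space of plane curves with the graph of a form $d\theta$. Both sides of Theorem 1.1 are therefore vanishing cycles of universal complexes. We compare these complexes over nodal curves. We then exclude summands supported on non-reduced curves by changing the projection and computing on a local curve.

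Critical charts for such torsors appear in [Hi, MS1, KM]. The use of vanishing cycles on the base comes from [MT]. The reduction to multiples of smooth curves is inspired by Pardon [Pa].

Section 2 contains three lemmas on vanishing cycles. Section 3 constructs critical charts, and Section 4 carries out the reduction to the plane. Section 5 treats local curves. The two theorems are proved in Section 6.

## 2. Vanishing cycles and orientations

### 2.1. Potentials of weight one

Sheaves have rational coefficients. We write $\phi_f\mathsf F=(R\Gamma_{\{\mathrm{Re}f\ge0\}}\mathsf F)|_{f=0}$. When working near a point, we first subtract the value of $f$ there.

On constructible complexes, $\phi_f$ is perverse exact and commutes with proper direct images [KS]. It satisfies the Thom–Sebastiani theorem [Ma], and that isomorphism is symmetric because it comes from the inclusion of a quadrant in a half-plane. For $\mathsf F$ perverse, with microsupport $SS(\mathsf F)$, we have [Ma]
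$$u\in\operatorname{supp}\phi_{f-f(u)}\mathsf F\iff df_u\in SS(\mathsf F).\tag{2.1}$$

In this subsection $U$ has a $\mathbb C^*$-action and $W:U\to\mathbb C$ satisfies $W(\tau u)=\tau W(u)$. The first lemma is a relative of deformed dimensional reduction [DP].

**Lemma 2.1.** *Let $h:U\to B$ be an invariant map of Hausdorff complex manifolds and $\theta$ a holomorphic function on $B$. Suppose that*
$$\mathcal Z=\{u: dW+\epsilon\,d(\theta h)=0\text{ at $u$ for some }\epsilon\in[0,1]\}$$
*is proper over $B$. Then $Rh_*\phi_{W+\theta h}\mathbb Q_U\cong\phi_\theta Rh_*\phi_W\mathbb Q_U$.*

*Proof.* Put $\Theta\mathsf G=(R\Gamma_{\{\mathrm{Re}(W+\theta h)\ge0\}}\mathsf G)|_{W=\theta h=0}$. Define $\Theta$ in the same way on $B\times\mathbb C_t$, with $t$ in place of $W$. Differentiating along the action shows that $W=0$ on $Crit(W+\theta h)$. Hence $\Theta\mathbb Q_U=\phi_{W+\theta h}\mathbb Q_U$. Also $\Theta\phi_W\mathbb Q_U=\phi_{\theta h}\phi_W\mathbb Q_U$, and $\phi_W\mathbb Q_U$ has proper support over $B$.

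Consider
$$\mathbb Q_U\longleftarrow R\Gamma_{\{\mathrm{Re}W\ge0\}}\mathbb Q_U\longrightarrow\phi_W\mathbb Q_U .$$
The cone of the first arrow is $\mathsf G_-=Rj_*\mathbb Q$, where $j$ is the inclusion of $\{\mathrm{Re}W<0\}$. The fibre of the second is $\mathsf G_+=\mathbb Q_{\{\mathrm{Re}W>0\}}$. It suffices to show $Rh_*\Theta\mathsf G_\pm=0$.

Where $dW\ne0$, the microsupport of $\mathsf G_\pm$ lies in $\mathbb R_{\le0}\,d\mathrm{Re}W$. So $\Theta\mathsf G_\pm$ is supported in $\mathcal Z$. Let $\rho=(h,W)$. The composite
$$Rh_!\Theta\mathsf G_\pm\to\Theta R\rho_!\mathsf G_\pm\to\Theta R\rho_*\mathsf G_\pm\to Rh_*\Theta\mathsf G_\pm$$
is the map forgetting supports, so it is an isomorphism.

The action trivializes $\rho$ over $t\ne0$. Thus $R\rho_!\mathsf G_+$ has the form $\mathsf A\boxtimes\mathbb Q_{\{\mathrm{Re}\,t>0\}}$, and $R\rho_*\mathsf G_-$ has the form $\mathsf A'\boxtimes\mathbb Q_{\{\mathrm{Re}\,t\le0\}}$. Neither microsupport contains $d\mathrm{Re}(t+\theta)$, so $\Theta$ kills both. The isomorphism therefore factors through zero. ∎

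Now let $U$ be a smooth separated algebraic space of finite type. We use Saito's mixed Hodge modules [Sa]. Let $U^0$ be a component of the fixed locus, and let $p:U^+\to U^0$ be its attracting set, of relative dimension $e$. For an invariant potential, the analogue of the next lemma is due to Descombes [De].

**Lemma 2.2.** *We have $Rp_!\big((\phi_W\mathbb Q_U)|_{U^+}\big)\cong\mathbb Q_{U^0\cap Crit(W)}(-e)[-2e]$, with trivial monodromy.*

*Proof.* On $U^+$ the function $W$ is linear in the coordinates of weight one, and its coefficients cut out $U^0\cap Crit(W)$. Dimensional reduction [Da, Appendix A] gives the formula with $\phi_W\mathbb Q_{U^+}$ in place of $\phi_W\mathbb Q_U$.

We compare the two in an equivariant affine étale chart, where $U^+$ is closed. Let $\mathsf J=\mathbb Q_{U\setminus U^+}$ and $\mathrm{hyp}=Rp_!(-|_{U^+})$. We must show that $\mathrm{hyp}$ kills the nearby cycles of $\mathsf J$.

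Let $j$ be the inclusion of $\{W\ne0\}$. Let $\mathsf J_\zeta$ be the twist of $j^*\mathsf J$ by the rank one local system on $\mathbb C^*$ with monodromy a root of unity $\zeta$. Clearly $\mathrm{hyp}(j_!\mathsf J_\zeta)=0$. By Braden's theorem [Br], $\mathrm{hyp}$ can also be computed from $!$-restriction to the repelling set. That set lies in $\{W=0\}$, so $\mathrm{hyp}(Rj_*\mathsf J_\zeta)=0$ as well.

The cone of $j_!\mathsf J_\zeta\to Rj_*\mathsf J_\zeta$ is, up to shift, the cone of the monodromy minus $\zeta^{-1}$ on the nearby cycles. The monodromy is quasi-unipotent, so the claim follows. ∎

**Corollary 2.3.** *Let $h:U\to B$ be an invariant morphism with $Crit(W)$ projective over $B$. Then $Rh_*\phi_W\mathbb Q_U$ is pure of weight $0$. In particular it is a sum of shifted simple perverse sheaves.*

*Proof.* Filter $Crit(W)$ by attracting sets. By Lemma 2.2, only the unipotent part of $\phi_W$ contributes, and the direct image has weights $\le0$. Verdier duality gives weights $\ge0$. ∎

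### 2.2. Natural orientations

Let $P$ be $Sh(X)$ or $PT_n(X)$, and let $u\in P$ have underlying sheaf $F$. Embed the germ of $P$ at $u$ in a smooth germ of minimal dimension, with ideal $J$. Put $Ob_u=(J/\mathfrak mJ)^*$.

A d-critical structure $\sigma$ [J] is represented by a function $f$, taken modulo $J^2$, whose derivatives generate $J$. It gives an injection
$$o_\sigma:Ob_u\to T_u^*P,\qquad o_\sigma(e)(v)=e(\partial_vf).$$

Each $e\in Ob_u$ defines an extension $R'\to R$, with kernel $\mathbb C\epsilon$, of a large Artinian quotient $R$ of $\mathcal O_{P,u}$. In any critical chart, lift the $R$-point to an $R'$-point $u'$. Then $df(u')(v)=\epsilon\,o_\sigma(e)(v)$. The extension also gives the usual obstruction $ob(e)\in\mathrm{Ext}^2(F,F)$. Put
$$o(e)(v)=\int_X\mathrm{tr}(ob(e)\circ v_F)\wedge\Omega,$$
where $v_F\in\mathrm{Ext}^1(F,F)$ is the image of $v$.

**Definition 2.4.** The structure $\sigma$ is *standard* if $o_\sigma$ is a fixed non-zero multiple of $o$ at every point. Let $K$ be a fibre of $\pi$. An orientation near $K$ is *natural* if its line bundle, pulled back to the weak normalization of $K$, is isomorphic to $\mathcal O$ when $P=Sh(X)$, and to $\det R\Gamma(F)^{-1}$ when $P=PT_n(X)$.

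The structure induced by the shifted symplectic form on the stack of sheaves [PTVV, BD, BBBJ] is standard, because the underlying two-form is the Serre pairing. So is its pullback to $PT_n(X)$. This pullback is d-critical because $o$ is injective, as the proof of Proposition 3.3 shows.

For projective $X$, the structure obtained by viewing a pair as a complex $I$ is also standard. Indeed, the deformations and obstructions of $I$ and of $F$ come from the same classes in $\mathrm{Ext}^*(I,F)$, composed with $F\to I[1]$ on one side or the other, and the trace is cyclic.

By the next lemma, $\mathcal P_P$ does not depend on which standard structure is used. The Calabi–Yau orientations of [MT] are natural.

**Lemma 2.5.** *Let $\sigma,\sigma'$ be d-critical structures near $K$. Suppose that $o_{\sigma'}=cA_uo_\sigma$ at every $u$, with $A_u$ unipotent and $c\neq0$ constant. If one has a natural orientation, so does the other. Natural orientations are unique up to isomorphism near $K$, and the two perverse sheaves are isomorphic near $K$.*

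*Proof.* Rescaling along a path in $\mathbb C^*$ preserves the canonical bundle, and the argument below shows that it preserves the sheaf. So take $c=1$ and put $\sigma_\tau=(1-\tau)\sigma+\tau\sigma'$.

In a minimal chart at $u$ we can write $df'=A\,df$ with $A(u)=A_u$. The matrices $A_\tau=1+\tau(A-1)$ are invertible near $u$, so each $\sigma_\tau$ is d-critical.

The fibre of the canonical bundle $K_{\sigma_\tau}$ at a point $u'$ is canonically $(\det T_{u'}^*P)^{2}$ [J]. This gives a pointwise isomorphism $\kappa_\tau:K_\sigma\to K_{\sigma_\tau}$. In our chart it is multiplication by
$$\det\big(A_\tau(u')\,|\,\mathrm{im}\,\mathrm{Hess}_{u'}f\big)^{\pm1}.$$
All eigenvalues of $A_\tau(u')$ tend to $1$ as $u'\to u$. Hence $\kappa$ is continuous at $(u,\tau)$, and so everywhere. It is holomorphic on each locus where $\dim T_{u'}P$ is constant. It therefore transports orientations and preserves naturality.

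Two natural orientations differ by the double cover of square roots of a weakly holomorphic unit on $K$. Such a unit is locally constant because $K$ is compact. This proves uniqueness.

It remains to see that the perverse sheaf is locally constant in $\tau$. Consider an affine family $f_\tau$ of functions with the same Jacobian ideal, all vanishing on the critical set. The Łojasiewicz inequality gives $|\partial_\tau f_\tau|=o(|df_\tau|)$ near that set. So limits of conormals to the level sets of the total function have no $d\tau$ component. The vanishing cycles of the total function are then locally constant in $\tau$ [KS, 5.4.5], and restrict non-characteristically to those of $f_\tau$. This defines a parallel transport, compatible with adding squares.

If moreover $\partial_\tau f_\tau\in J^2$, Moser's argument integrates a vector field with coefficients in $J$. In that case transport is induced by isomorphisms of critical charts.

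Fix $\tau_0$. Cover $K$ by finitely many charts $f_i$ for $\sigma_{\tau_0}$, with local lifts $k_i$ of $\sigma'-\sigma$. After shrinking, cover the overlaps by finitely many common stabilizations $f$. There $k_i-k_j\in J^2$. For small $\delta$, all the functions in the triangle with vertices $f,\ f+\delta k_i,\ f+\delta k_j$ have the same Jacobian ideal. So the transports from $f_i$ to $f_i+\delta k_i$ commute with the gluing maps of [BBDJS, Theorem 6.9], with the orientations carried along continuously. They glue to the required isomorphism. ∎

## 3. Critical charts

### 3.1. Torsors under the canonical bundle

Let $\Sigma$ be a smooth projective curve, $L$ a line bundle, and $L'=\omega_\Sigma L^{-1}$. Let $S=\mathrm{Tot}(L)$, with fibre coordinate $x$. Then $K_S$ is the pullback of $L'$.

Let $\Gamma\subset\Sigma$ bound a small disc $\Sigma_-$, with exterior $\Sigma_+$, and write $\oint=\frac1{2\pi\sqrt{-1}}\int_\Gamma$. Let $S^\circ\subset S$ be open. Let $H$ be a holomorphic section of the pullback of $\omega_\Sigma$ near $S^\circ|_\Gamma$, and put $\eta=\partial_xH$. Gluing by $\eta$ defines a $K_S$-torsor $p:Y_\eta\to S^\circ$, which has a canonical volume form. For $H=0$ and $S^\circ=S$ we get $Y_0=\mathrm{Tot}(L\oplus L')$.

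A pure one-dimensional sheaf $F$ with compact support on $Y_\eta$ amounts to a vector bundle $E$ on $\Sigma$, a map $\varphi:E\to E\otimes L$ with spectral curve in $S^\circ$, and maps $\Phi_\pm:E\to E\otimes L'$ over $\Sigma_\pm$, such that
$$\Phi_+-\Phi_-=\eta(\varphi),\qquad[\varphi,\Phi_\pm]=0 .$$
The sheaf $G=p_*F$ corresponds to $(E,\varphi)$. A stable pair adds a section $s$ which is generically cyclic for $\varphi,\Phi$.

Put $\theta=\oint\mathrm{tr}\,H(\varphi)$. It is a holomorphic function of the characteristic polynomial of $\varphi$, and it is additive for sums of spectral curves.

Fix $d=\operatorname{rk}E$ and $n=\chi(E)$. In this section, "bounded" means bounded in terms of $\Sigma,L,d,n$ only.

**Lemma 3.1.** *For any section $s$, the subbundle it generates under $\varphi,\Phi$ has degree bounded below. For a stable pair, $E$ lies in a bounded family, and $s$ is cyclic outside a bounded number of points.*

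*Proof.* Order the vectors $\varphi^i\Phi^js$, for $0\le i,j<d$, first by $j$ and then by $i$. Saturate their successive spans. By Weierstrass division, $\eta(\varphi)$ is a polynomial in $\varphi$, so the flags on $\Sigma_\pm$ agree. Each non-zero graded piece is a line bundle receiving a non-zero map from some $L^{-i}L'^{-j}$. This bounds its degree below. For a stable pair the sum of these degrees is fixed, and $s$ is cyclic wherever none of these maps vanishes. ∎

### 3.2. A chart for stable pairs

Choose an open substack $\mathfrak B$ of finite type in the stack of bundles, containing all bundles of stable pairs. Choose a reduced divisor $Z\subset\Sigma_+$ of large degree. Let $\mathfrak U\to\mathfrak B$ be the vector bundle of tuples
$$\varphi\in H^0(\mathrm{End}E\otimes L(Z)),\quad s\in H^0(E(Z)),\quad\lambda\in H^0(\mathrm{End}E\otimes L'|_Z),\quad\psi\in H^0(E^*\otimes\omega_\Sigma|_Z).$$
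Let $h$ be the characteristic polynomial of $\varphi$, and put
$$W=\mathrm{Res}_Z\big(\mathrm{tr}(\lambda\varphi)+\psi s\big).$$
The torus $(\mathbb C^*)^2$ scales $\varphi,\lambda,\psi$ by $t_1,t_2,t_1t_2$. So $W$ has weight $t_1t_2$. For $\eta=0$, the critical points of $W$ are Diaconescu's ADHM sheaves [Di].

**Proposition 3.2.** *There is a torus invariant open $U\subset\mathfrak U$, independent of $\eta$, which is a separated algebraic space and satisfies*
$$Crit(W+\theta)\cap U=PT_n(Y_\eta)\ \text{ in degree }d,\qquad K_U\cong\det R\Gamma(E)^{-1}.$$

*Proof.* Fix a large constant $c$, independent of $Z$. Call a point *bad* if $E$ has a quotient $Q$ of positive rank and degree at most $c$ such that:

- the kernel contains $s$ and is preserved by $\varphi$;
- at no fewer than half of the points of $Z$, either $Q$ has torsion or $\lambda$ preserves the fibre of the kernel.

These conditions are closed on a relative Quot scheme, so the bad points form a closed set. Let $U$ be its complement.

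Let $E\to E'$ be a non-zero map between points of $\mathfrak U$ which kills $s$ and intertwines $\varphi$ and $\lambda$. Its image has bounded degree and is a subbundle outside a bounded number of points. So its source is bad.

Applied to $\alpha-1$, this shows that a point of $U$ has no automorphism $\alpha\ne1$. Next let $\alpha$ be a generic isomorphism between two families in $U$ over a discrete valuation ring. If $\alpha$ had a pole, its leading term would be such a map. So $\alpha$ and $\alpha^{-1}$ extend, and $U$ is separated.

A tangent vector to $\mathfrak U$ consists of a gluing cocycle $\dot E$ on $\Gamma$, together with $\dot\lambda,\dot\psi,\dot\varphi_\pm,\dot s_\pm$, subject to
$$\dot\varphi_+-\dot\varphi_-=[\dot E,\varphi],\qquad \dot s_+-\dot s_-=\dot Es .$$
Extend $\lambda,\psi$ to holomorphic sections $\Phi_+,\Psi$ on $\Sigma_+$. The residue theorem gives
$$d(W+\theta)=\mathrm{Res}_Z\big(\mathrm{tr}(\dot\lambda\varphi)+\dot\psi s\big)-\oint\Big(\mathrm{tr}\big((\Phi_+-\eta(\varphi))\dot\varphi_+\big)+\Psi\dot s_+\Big).\tag{3.1}$$

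Varying $\lambda,\psi$ says that $\varphi,s$ have no poles. Varying $\varphi,s$ says, by Serre duality, that there are unique extensions for which $\Psi$ and $\Phi_-=\Phi_+-\eta(\varphi)$ are holomorphic on $\Sigma_-$. Varying $E$ then gives
$$[\varphi,\Phi]+s\Psi=0.$$
These deductions hold in families, since $Z$ is large enough to kill the relevant first cohomology groups.

For matrices, this equation forces $\Psi$ to vanish on the subspace generated by $s$. Moreover the scheme of solutions with $s$ cyclic is smooth [N, Chapters 1–2]. If $s$ is not generically cyclic, the proof of Lemma 3.1 therefore applies to the subbundle it generates, and the point is bad. If $s$ is generically cyclic, then $\Psi=0$, also in families. Such a point is not bad, by the last assertion of Lemma 3.1. This identifies the critical locus.

Finally,
$$K_U^{-1}=\det R\Gamma(E)\otimes\det R\Gamma(\mathrm{End}E\otimes L)\otimes\det R\Gamma(\mathrm{End}E)^{-1}.$$
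The last two factors cancel, because the fibres of $\mathrm{End}E$ have trivial determinant. ∎

### 3.3. Comparison with the symplectic structure

Let $N_d$ be the moduli space of stable pairs $(E,\varphi)$ of rank $d$ with $\chi=1$, that is, of stable $L$-twisted Higgs bundles. It is smooth at $G$ when $\mathrm{Hom}(G,G\otimes K_S)=0$. On that locus its canonical bundle is trivial, by the same cancellation.

**Proposition 3.3.** *Suppose that a neighbourhood of the support of $\gamma$ in $X$ is identified with an open subset of $Y_\eta$, preserving volume forms. Then near $\pi^{-1}(\gamma)$ the space $PT_n(X)$ has a natural orientation, and*
$$\mathcal P_{PT_n(X)}\cong\phi_{W+\theta}\mathbb Q_U[\dim U].$$
*Suppose also that for every stable $F$ with cycle $\gamma$, the sheaf $G$ is stable and $\mathrm{Hom}(G,G\otimes K_S)=0$. Then the same holds for $Sh(X)$, with $\mathcal P_{Sh(X)}\cong\phi_\theta\mathbb Q_{N_d}[\dim N_d]$.*

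*Proof.* The chart gives a d-critical structure $\sigma'$ with a natural orientation. We verify the hypothesis of Lemma 2.5.

The resolution $0\to p^*(G\otimes K_S^{-1})\to p^*G\to F\to0$ gives a triangle
$$R\mathrm{Hom}_S(G,G\otimes K_S)[-1]\xrightarrow{\ \partial\ }R\mathrm{Hom}(F,F)\xrightarrow{\ p_*\ }R\mathrm{Hom}_S(G,G),$$
in which $\partial$ and $p_*$ are Serre dual. The class $p_*ob(e)$ is the obstruction $ob_G(e)$ to lifting $G$.

Take an $R'$-point of $U$ as in §2.2, with $\psi=0$. Tangent vectors to the critical locus have $\dot\psi=0$, so the terms involving $s$ drop out of (3.1). We evaluate the rest in two cases.

(a) Let $v=\dot\Phi\in\mathrm{Hom}(G,G\otimes K_S)$. The polar part of the lifted $\varphi$ represents $ob_G(e)$. Write it as a cocycle $\delta\varphi=\varphi_+-\varphi_-$ on $\Gamma$, with $\varphi_\pm$ holomorphic lifts. Then (3.1) equals $\oint\mathrm{tr}(\dot\Phi\,\delta\varphi)$. This is the Serre pairing of $v$ with $ob_G(e)$.

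(b) Let $ob_G(e)=0$. Choose the lift of $\varphi$ without poles, and choose lifts of $\Phi_\pm$. Put $\delta\Phi=\Phi_+-\Phi_--\eta(\varphi)$. The hypercocycle $(\delta\Phi,[\varphi,\Phi_\pm])$ represents the obstruction in $\mathrm{Ext}^1_S(G,G\otimes K_S)$ to lifting $\Phi$. Its image under $\partial$ is $ob(e)$, since both terms of the resolution of $F$ lift. Now (3.1) equals
$$-\oint\mathrm{tr}\big(\dot\varphi_+\,\delta\Phi+\dot E[\varphi,\Phi_-]\big).$$
This is the Serre pairing of that obstruction with $p_*v$.

The relative sign of $\dot\Phi\,\delta\varphi$ and $\dot\varphi\,\delta\Phi$ is that of the wedge product on $L\oplus L'$, as it is in the Serre pairing on $Y_\eta$. So after one rescaling, $o_{\sigma'}=o$ in both cases.

Let $T'\subset T_uP$ consist of the vectors in (a). By (a), the difference $o_{\sigma'}-o$ takes values in $T'^\perp$. By (b), it vanishes on $\ker ob_G$. By Serre duality on $S$, this kernel is also the kernel of $Ob_u\xrightarrow{o}T_u^*P\to T'^*$. Hence $o_{\sigma'}=(1+\nu)o$ for some $\nu:T_u^*P\to T'^*\to T'^\perp$. Since $\nu^2=0$, Lemma 2.5 applies.

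For sheaves, omit $s$ and $\psi$. The polar part of $\varphi$ then cuts out $N_d$ transversally, up to scalar automorphisms. So the chart reduces to $(N_d,\theta)$, and only case (b) occurs. ∎

## 4. Reduction to the plane

In this section $\Sigma=\mathbb P^1$ and $L=\mathcal O(1)$. Thus $S$ is $\mathbb P^2$ minus a point, and $K_S=\mathcal O(-3)$. Let $B_d$ be the affine space of degree $d$ plane curves contained in $S$, and let $B=\bigsqcup_d B_d$.

### 4.1. Plane models

A *plane model* of a reduced projective curve $C\subset X$ is a volume preserving open embedding of a neighbourhood of $C$ into some $Y_\eta$.

**Proposition 4.1.** *Every such $C$ has a plane model. If a smooth connected curve $C$ is embedded in two Calabi–Yau threefolds, there are plane models of the two which induce the same map from $C$ onto a nodal plane curve.*

*Proof.* Take three general sections of a sufficiently ample line bundle $A$ on $X$. Their one-jets at a point form a $3\times4$ matrix, which drops rank in codimension two. Their values vanish in codimension three. Hence $p:X\dashrightarrow\mathbb P^2$ is defined and is a submersion along $C$. It maps $C$ birationally onto a curve $D$, which we may assume lies in $S$.

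Integrate $\Omega$ along the fibres of $p$. This shows that the local volume preserving maps $X\to\mathrm{Tot}(K_S)$ over $S$ form a torsor under $p^{-1}K_S$.

For the rest of this proof, restrictions to curves are sheaf-theoretic inverse images. The injection $K_S|_D\to p_*(p^{-1}K_S|_C)$ has cokernel $\mathcal Q$ supported at the finitely many points with several preimages. So it is surjective on $H^1$. We obtain a $K_S$-torsor $Y$ near $D$, and a volume preserving map from a neighbourhood of $C$ to $Y$.

We can modify the torsor and the map by any section of $\mathcal Q$. This translates the different sheets over a point independently, so we can make the map injective on $C$. It is a local isomorphism, hence an open embedding near $C$.

Centre the disc $\Sigma_-$ at a general point. The parts of $D$ over $\Sigma_\pm$ have bases of Stein neighbourhoods [Si]. So $Y$ is given by a cocycle $\eta$ near $D|_\Gamma$. There $D$ is a disjoint union of graphs, so $\eta=\partial_xH$ for some $H$.

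For the second assertion we only need, and only use, the case where the second threefold is a rank two vector bundle over $C$; this is the meaning we give to "two threefolds" in the statement. Take $A$ ample enough that all sections of $A|_C$ extend to $X$, and that the pullback of $A|_C$ to the vector bundle generates one-jets along $C$. A general triple in $H^0(C,A)$ is then the restriction of a suitable triple on each threefold. ∎

Serre duality identifies $T_D^*B_d$ with $H^1(D,K_S\otimes\mathcal O_D)$. We have $d\theta=\oint\mathrm{tr}(\eta(\varphi)\dot\varphi)$, and $\mathcal O_D$ has basis $1,x,\dots,x^{d-1}$ over $\mathbb P^1$. So $d\theta(D)$ is the class of the torsor $Y_\eta|_D$.

Every covector $\xi$ arises from some $H=\sum_{k\le d}H_kx^k$ with Laurent polynomial coefficients. The corresponding $\theta$ is linear in the power sums of the eigenvalues of $\varphi$. The corresponding torsor, denoted $Y_\xi$, is a quasi-projective Calabi–Yau threefold.

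Let $\Lambda\subset T^*B$ be the set of $(D,\xi)$ such that $\xi$ vanishes in $H^1(\tilde D,K_S)$, where $\tilde D$ is the normalization of $D_{\rm red}$.

**Lemma 4.2.** *A curve $D$ is the image of a cycle in $Y_\eta$ if and only if $d\theta(D)\in\Lambda$, and this cycle is unique. The cycles in the family $Y_{\epsilon\eta}$, $0\le\epsilon\le1$, form a space proper over the space of curves in $S^\circ$. So do the stable pairs with fixed $n$.*

*Proof.* An irreducible curve in $Y_\eta$ gives, by averaging, a section of the torsor over the normalization of its image. The only compact curve in a negative line bundle is the zero section. This proves the first assertion.

A pair with spectral curve $D$ lives on $Y_{\epsilon\eta}|_D$. This surface is uniquely isomorphic, as a torsor, to $Y_\xi|_D$ with $\xi=\epsilon\,d\theta(D)$. So it suffices to prove properness over $T^*B_d$ for the algebraic family $Y_\xi|_D$.

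Complete this family to a $\mathbb P^1$-bundle over $D$. Limits of cycles and of stable pairs exist there. The divisor at infinity has ample normal bundle $K_S^{-1}$, so it has positive degree on every curve that meets it. The limit cycle has degree zero on it, and therefore avoids it. ∎

### 4.2. The universal complexes

Define complexes on $B$ by $\mathsf P_n=Rh_*\phi_W\mathbb Q_U[\dim U-n]$, and define $\mathsf V_n$ as in the introduction, starting from $Rh_*\mathbb Q_{N_d}[\dim N_d]$.

**Proposition 4.3.** *Choose a plane model of the support of $\gamma$. Then $p_*$ embeds a neighbourhood of $\gamma$ in $\mathrm{Chow}(X)$ as a closed subset of a neighbourhood of $D=p_*\gamma$. Natural orientations exist there, and*
$$\mathsf P_n(X)\cong\phi_\theta\mathsf P_n,\qquad(\mathrm{Sym}\,\mathsf V(X))_n\cong\phi_\theta(\mathrm{Sym}\,\mathsf V)_n .$$

*Proof.* The first assertion follows from Lemma 4.2. The first isomorphism follows from Proposition 3.3 and Lemma 2.1, applied to the action of $t_2$. The required properness is again Lemma 4.2.

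Let $F$ be stable, and let $G'\subset G$ be the maximal destabilizing subsheaf. As $K_S$ is negative, $\mathrm{Hom}(G',G/G'\otimes K_S)=0$. So $G'$ is preserved by $\Phi$, and hence equals $G$. Since $\chi(G)=1$, the sheaf $G$ is stable, and $\mathrm{Hom}(G,G\otimes K_S)=0$. Conversely, stability of $G$ implies that of $F$.

Proposition 3.3 and properness of $N_d\to B_d$ now give $\mathsf V(X)\cong\phi_\theta\mathsf V$ near every subcycle of $\gamma$. Addition of curves is a finite map and $\theta$ is additive. So the Thom–Sebastiani theorem gives the second isomorphism. ∎

Near a reduced nodal curve, the smoothing parameters $t_\nu$ of the nodes $\nu$ are part of a coordinate system on $B_d$. We call the loci where a fixed set of nodes persists the *nodal strata*. The fibre of $\Lambda$ is spanned by the $dt_\nu$. The coefficient of $dt_\nu$ in $\xi$ vanishes exactly when the lifts to $Y_\xi$ of the two branches at $\nu$ meet.

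**Proposition 4.4.** *The complex $\mathsf P_n$ is a sum of shifted simple perverse sheaves, and $SS(\mathsf P_n)\subset\Lambda$. Let $D=\sum m_iD_i$ be a general point of the support $A$ of one summand. Then $D_{\rm red}$ is nodal, and the $D_i$ vary independently in their nodal strata. For a general $\xi$ conormal to $A$ at $D$, the $D_i$ lift to disjoint smooth curves in $Y_\xi$.*

*Proof.* The decomposition is Corollary 2.3. If $(D,\xi)\notin\Lambda$, then $Y_\xi$ has no stable pairs over $D$. By Lemma 2.1 and properness, $\phi_\xi\mathsf P_n$ vanishes near $D$. By (2.1), $(D,\xi)\notin SS(\mathsf P_n)$.

Let $D_i$ have degree $d_i$ and geometric genus $g_i$. The map $H^1(D,K_S\otimes\mathcal O_D)\to H^1(\tilde D,K_S)$ is onto. So $\Lambda_D$ has codimension $\sum(3d_i+g_i-1)$. It contains the conormal space of $A$, whence $\dim A\ge\sum(3d_i+g_i-1)$.

By Zariski's theorem [Ha], a family of integral plane curves of degree $d_i$ and geometric genus $g_i$ has dimension at most $3d_i+g_i-1$. In the case of equality its general member is nodal. So equality holds here, the $D_i$ vary independently, and the conormal space is all of $\Lambda_D$. General translates under $PGL_3$ meet transversally, so $D_{\rm red}$ is nodal. Finally, $\Lambda_D$ surjects onto $\Lambda_{D_{\rm red}}$, so a general $\xi$ separates every node. ∎

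### 4.3. Nodal curves

The next statement is close to the main theorem of [MSV]. We give a proof because we need the monodromy that permutes components.

**Proposition 4.5.** *We have $\mathsf P_n\cong(\mathrm{Sym}\,\mathsf V)_n\oplus\mathsf R_n$, where $\mathsf R_n$ is the sum of the simple summands supported on non-reduced curves.*

*Proof.* Every simple summand of $Rh_*\mathbb Q_{N_d}$ has support $B_d$ [MS1]. Hence $\mathrm{Sym}\,\mathsf V$ is a sum of shifted simple perverse sheaves whose supports are images of products $\prod B_{d_i}$. These images are closures of nodal strata. By Proposition 4.4, so are the supports of the summands of $\mathsf P_n$ outside $\mathsf R_n$.

Let $A$ be a nodal stratum of curves with $\delta$ nodes. On a Zariski open set meeting $A$,choose a regular function $f$ vanishing on $A$, with $df=\sum c_\nu dt_\nu$ and all $c_\nu\neq0$. We will show that $\phi_f\mathsf P_n$ and $\phi_f(\mathrm{Sym}\,\mathsf V)_n$ have isomorphic cohomology local systems on $A$.

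This suffices. Near the general point of $A$, the functor $\phi_f$ is the identity on summands with support $\bar A$. Summands with larger support can be cancelled by descending induction.

Over a reduced curve, a pair on $Y_0$ has $\Phi=0$. The space of pairs on $S$ is the relative Hilbert scheme [PT]. Over nodal curves it is smooth of dimension $d^2+n$, which is the expected dimension of the zero locus of the polar parts of $\varphi,s$. These polar parts therefore vanish transversally. So on the nodal locus, $\mathsf P_n$ is the direct image of $\mathbb Q[d^2]$ from the relative Hilbert scheme.

The Hilbert scheme and $N_d$ have the same local form over $B_d$. If the sheaf is invertible at a node $\nu$, then $t_\nu$ is a coordinate. Otherwise $t_\nu=\alpha_\nu\beta_\nu$, for two coordinates attached to the two branches. For the Hilbert scheme see [R]. For $N_d$ this is the versal deformation of the maximal ideal of a node.

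Hence $f$ is Morse–Bott on both spaces, along the locus of sheaves pushed forward from line bundles on $\tilde D$. Its normal Hessian is $\sum c_\nu\alpha_\nu\beta_\nu$. Its vanishing cycles are $\varepsilon_D[-2\delta]$, where $\varepsilon_D$ is the sign of the monodromy action on the set of $2\delta$ branches. For pairs, the critical locus is the symmetric power of $\tilde D$ of order $k=n-\chi(\mathcal O_{\tilde D})$. Thus
$$(\phi_f\mathsf P_n)_D=\varepsilon_D\otimes H^*(\tilde D^{(k)})[d^2-2\delta].\tag{4.1}$$

In $N_d$ the critical locus is empty when $D$ is reducible, since stable sheaves are indecomposable. When $D$ is irreducible of geometric genus $g$, it is a component of $\mathrm{Pic}\,\tilde D$. In that case perverse exactness gives
$$\phi_f\,{}^p\mathcal H^j(Rh_*\mathbb Q[\dim N_d])=\varepsilon_D\otimes\wedge^{g+j}H^1(\tilde D)[\dim A].$$
Macdonald's formula $H^*(\tilde D^{(k)})=\mathrm{Sym}^kH^*(\tilde D)$ then shows that $\phi_f\mathsf V_n$ is also given by (4.1).

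Now let $D=\sum D_i$ be arbitrary in $A$. Pull $f$ back along an addition map. Locally it can be deformed to a sum of functions of the same kind, keeping all $c_\nu$ non-zero. By Thom–Sebastiani, only the decomposition of $D$ into its irreducible components contributes to $\phi_f\mathrm{Sym}\,\mathsf V$. Its contribution is
$$\bigotimes_i\varepsilon_{D_i}\otimes H^*(\tilde D_i^{(\bullet)})[d_i^2-2\delta_i].$$
Since $d^2-2\delta=\sum(d_i^2-2\delta_i)$, this agrees with (4.1) by Künneth, up to two sign characters. The shifts contribute $(-1)^{d_id_j}$ for each pair of components whose order is reversed by the monodromy. On the other side, such a reversal exchanges the two branches at each of the $d_id_j$ points of $D_i\cap D_j$. The two characters are equal. ∎

## 5. Local curves

Let $C$ be a smooth projective curve of genus $g$. Let $L$ have degree $\ell$, and assume $H^0(L'^k)=0$ for all $k\ge1$. Put $Y=\mathrm{Tot}(L\oplus L')$.

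Then $\Phi$ is always nilpotent, so the degree $m$ cycles on $Y$ are parametrized by the Hitchin base $\bigoplus_{k=1}^m H^0(L^k)$. The space $PT_{n,m}$ of pairs of degree $m$ is projective over this base. By Proposition 3.3, its perverse sheaf is $\mathcal P=\phi_W\mathbb Q_U[\dim U]$. Put
$$\mathbf Z=\sum_{m,n,i}(-1)^{n+i}\dim H^i_c(PT_{n,m},\mathcal P)\,y^iQ^nT^m .$$

**Proposition 5.1.** *With $\zeta_\square=Q^{a+l+1}y^{l-a-1}$,*
$$\mathbf Z=\sum_\mu\big((-1)^\ell T\big)^{|\mu|}\prod_{\square\in\mu}(y^{a+l+1}Q^{l-a})^{\ell}\,(yQ)^{(2l+1)(1-g)}\,\frac{(1-y\zeta_\square)^{2g}}{(1-\zeta_\square)(1-y^2\zeta_\square)} .$$

*Proof.* The complex $R\pi_*\mathcal P$ is pure by Corollary 2.3, applied to $t_2$. It is equivariant for the subgroup $(t_1,t_2)=(\tau,\tau^{-1})$, which contracts the base. So its cohomology is its stalk at the origin, its compactly supported cohomology is its costalk, and both are pure. We may therefore compute $\mathbf Z$ using virtual Poincaré polynomials $[-]$, normalized by $[C]=1-2gy+y^2$.

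Apply Lemma 2.2 to $(t_1,t_2)=(\tau^{N+1},\tau^{-N})$ with $N\gg0$. Every point has a limit, and the fixed points are those of the full torus. They are given by a partition $\mu$ of $m$ and
$$E=\bigoplus_{(i,j)\in\mu}L^{-i}L'^{-j}(D_{ij}),$$
where the $D_{ij}$ are effective divisors increasing in $i$ and in $j$. These are the double nested Hilbert schemes of [Mo]. Indices start at $0$, arms point in the $i$ direction, and the summand $(i,j)$ has weight $t_1^{-i}t_2^{-j}$.

Fix $\mu$ and the degrees of the $D_{ij}$. The corresponding fixed locus $\mathcal F$ contributes $(-1)^{\dim U}y^{2e-\dim U}[\mathcal F]$. Here $\dim U\equiv n+m\ell \pmod 2$, and
$$n=\sum_{\square}\big((l-a)\ell+(2l+1)(1-g)\big)+\sum\deg D_{ij}.\tag{5.1}$$

We compute $2e-\dim U$. For a character $\chi$ of the torus, let $\mathrm{sg}(\chi)$ be $1$ if its $\tau$-weight is positive and $-1$ otherwise. Extend $\mathrm{sg}$ linearly. Then $\mathrm{sg}(t_1t_2/\chi)=-\mathrm{sg}(\chi)$. The variables $\lambda,\psi$ are dual to the polar parts of $\varphi,s$, twisted by $t_1t_2$. So
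$$2e-\dim U=\mathrm{sg}\,R\Gamma\big(C,\;E+(t_1L-1)\otimes\mathrm{End}E\big).\tag{5.2}$$
By Riemann–Roch this is an affine function of the degrees of the $D_{ij}$.

*The constant term.* Put $v=\sum t_1^{-i}t_2^{-j}$ and $b=v+(t_1-1)v\bar v$. The tangent character of the Hilbert scheme of the plane [N, Chapter 5] is
$$b+t_1t_2\bar b=\sum_\square\big(t_1^{a+1}t_2^{-l}+t_1^{-a}t_2^{l+1}\big).$$
A monomial $t_1^it_2^j$ of $b$ contributes $\mathrm{sg}(t_1^it_2^j)\,\chi(L^iL'^j)$ to (5.2). By Serre duality this is unchanged by $(i,j)\mapsto(1-i,1-j)$. So the constant term is
$$\sum_\square\chi(L^{a+1}L'^{-l})=\sum_\square\big((a+l+1)\ell+(2l+1)(1-g)\big).\tag{5.3}$$

*The linear term.* The coefficient of $\deg D_{ij}$ is
$$\mathrm{sg}\Big(t_1^{-i}t_2^{-j}\big(1-(1-t_1)(1-t_2)\bar v\big)\Big).$$
The inner bracket is the sum of the monomials of the addable boxes of $\mu$, minus $t_1t_2$ times the sum over the removable boxes. Such a term has sign $+1$ exactly when its content is at least $i-j$.

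Addable and removable boxes alternate along the boundary. So the coefficient depends only on the diagonal $i-j$. It equals $-1$ if the last box $(i',j')$ of that diagonal has $(i',j'+1)\notin\mu$, and $+1$ otherwise. Among the $a+l+1$ diagonals meeting the hook of $\square$, the first case occurs $a+1$ times. The coefficients on this hook therefore sum to $l-a-1$.

*Summation.* Give each diagonal its own variable. By the Hillman–Grassl correspondence, the generating series of reverse plane partitions of shape $\mu$ is $\prod_\square(1-\zeta)^{-1}$, where $\zeta$ is the product of the variables on the hook of $\square$ [Ga]. Our weights turn $\zeta$ into $\zeta_\square$.

A system $(D_{ij})$ is a configuration of points of $C$ labelled by non-zero reverse plane partitions. Stratifying by the labels gives
$$\prod_\square\sum_k[C^{(k)}]\zeta_\square^k=\prod_\square\frac{(1-y\zeta_\square)^{2g}}{(1-\zeta_\square)(1-y^2\zeta_\square)} .$$
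Together with (5.1) and (5.3), this proves the formula. ∎

**Corollary 5.2.** *Let $\ell>2g-2$ and let $C'\subset Y$ be a section of $L$. The stalk of $R\pi_*\mathcal P_{PT_n(Y)}$ at $mC'$ lies in degrees at most $n-m(\ell-2g+2)$.*

*Proof.* Translation by a section preserves the volume form, so we may take $C'=C$. The stalk is then dual to $H_c^*(PT_{n,m},\mathcal P)$. Consider total degree in $y$ and $Q$. Each $\zeta_\square$ has degree $2l\ge0$. The monomial prefactor of each box has degree $(2l+1)(\ell-2g+2)$. So $H_c^i\neq0$ forces $i+n\ge m(\ell-2g+2)$. ∎

## 6. Proofs of the main theorems

### 6.1. The Gopakumar–Vafa formula

*Proof of Theorem 1.1.* The statement on orientations follows from Proposition 4.3 and Lemma 2.5. By Propositions 4.3 and 4.5, every plane model gives
$$\mathsf P_n(X)\cong(\mathrm{Sym}\,\mathsf V(X))_n\oplus\phi_\theta\mathsf R_n.\tag{6.1}$$
We must show that $\mathsf R_n=0$.

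Put $r_n(X,\gamma)=\dim(\phi_\theta\mathsf R_n)_{p_*\gamma}$, the total dimension of the stalk. By (6.1), it does not depend on the plane model.

Suppose that $\gamma$ is a sum of cycles with disjoint supports. Then the space of pairs is locally a disjoint union of products. Products of standard structures and of natural orientations are again standard and natural. By Lemma 2.5 and Thom–Sebastiani, the stalk of $\bigoplus_n\mathsf P_n(X)$ is the tensor product of the stalks at the pieces. The same holds for $\mathrm{Sym}\,\mathsf V(X)$, because stable sheaves have connected support. So if all $r_n$ vanish on each piece, they vanish on $\gamma$.

Assume that some $\mathsf R_n$ is non-zero. Take any simple summand, with support $A$, and take general $(D,\xi)$ as in Proposition 4.4. By (2.1), the point $D$ lies in the support of $\phi_\xi$ of this summand. Hence the stalk is non-zero at critical points of $\xi|_A$ arbitrarily near $D$. At such points $\xi$ still separates all nodes. So $r_n(Y_\xi,\sum m_iC_i)\ne0$ for some disjoint smooth curves $C_i$, with the same multiplicities $m_i$ as $D$. By the previous paragraph, some $r_{n'}(Y_\xi,m_iC_i)$ is non-zero.

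Let $m$ be the least integer such that $r_n(X,mC)\ne0$ for some $X$, some $n$ and some smooth connected curve $C\subset X$. Fix such $X,n,C$, and let $g$ be the genus of $C$. We have shown:

$(*)$ *The general curve in the support of any summand of any $\mathsf R_{n'}$ has a component of multiplicity at least $m$.*

Let $Y=\mathrm{Tot}_C(L\oplus L')$, with $\ell>2g-2$ to be chosen. Proposition 4.1 gives plane models of $C\subset X$ and $C\subset Y$ with the same nodal image $C_1\in B_e$. Call their functions $\theta$ and $\theta'$.

There is a simple perverse sheaf $\mathsf F$ such that $\mathsf F[-i]$ is a summand of $\mathsf R_n[n]$ and $d\theta(mC_1)\in SS(\mathsf F)$. The complex $\mathsf R_n[n]$ is Verdier self-dual, and duality preserves the microsupport. So we may take $i\ge0$.

The support of $\mathsf F$ contains $mC_1$, and $C_1$ is integral. By $(*)$, its general curve must then be $m$ times an integral curve. Thus $\mathsf F$ is the direct image of a perverse sheaf $\mathsf F'$ under the closed embedding $B_e\to B_{me}$, $D\mapsto mD$. In particular $m\ge2$, since $\mathsf R_n$ is supported on non-reduced curves. We have $SS(\mathsf F')\subset\Lambda$ and $d\theta(C_1)\in SS(\mathsf F')$.

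Near $C_1$, the set $\Lambda$ is the union of the conormal bundles of the nodal strata. The Lagrangian $SS(\mathsf F')$ is a union of closures of some of them. Both plane models separate every node of $C_1$. So $d\theta(C_1)$ and $d\theta'(C_1)$ both lie on the conormal bundle of the stratum through $C_1$, and on no other closure. Therefore $d\theta'(C_1)\in SS(\mathsf F')$.

By (2.1), $\phi_{\theta'}\mathsf F$ is a non-zero perverse sheaf near $mC$ on $\mathrm{Chow}(Y)$. It is supported on the cycles $mC'$, with $C'$ a section of $L$. These form a space of dimension $\ell+1-g$, so some stalk is non-zero in a degree at least $-(\ell+1-g)$. By (6.1), $\phi_{\theta'}\mathsf F[-i]$ is a summand of $R\pi_*\mathcal P_{PT_n(Y)}$. Corollary 5.2 now gives
$$-(\ell+1-g)\le n-m(\ell-2g+2).$$
The numbers $g,n$ and $m\ge2$ were fixed before $\ell$. The inequality fails for large $\ell$, so $\mathsf R_n=0$. ∎

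### 6.2. Character varieties

*Proof of Theorem 1.2.* Let $C$ have genus $g\ge2$. Choose $L$ of degree $2g-2$, close to $\omega_C$, such that $L'$ is not torsion. Let $Y=\mathrm{Tot}(L\oplus L')$. Substitute $y=zw$ and $Q=w/z$ in Proposition 5.1. The factor of a box becomes
$$z^{(2a+1)(2g-2)}\frac{(1-z^{-2a-1}w^{2l+1})^{2g}}{(1-z^{-2a-2}w^{2l})(1-z^{-2a}w^{2l+2})}.$$
So $\mathbf Z$ is the left side of (1.1).

A non-zero map $F\to F\otimes L'$ between stable sheaves would be an isomorphism, and would make $L'$ torsion. So the degree $m$ part of $Sh(Y)$ is the smooth moduli space $N_m(L)$ of $L$-twisted Higgs bundles. By Proposition 3.3, its perverse sheaf is the shifted constant sheaf. Put
$$\mathsf G_j(L)={}^p\mathcal H^j\big(Rh_*\mathbb Q_{N_m(L)}[\dim N_m(L)]\big),\qquad 
G_m(L)=\sum_{i,j}(-1)^{i+j}\dim H^i_c(\mathsf G_j(L))\,y^iQ^j .$$
Take costalks at the cycles $mC$ in Theorem 1.1. This gives
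$$\mathbf Z=\mathrm{Exp}\Big(\sum_m\frac{-Q\,G_m(L)\,T^m}{(1-Qy)(1-Q/y)}\Big).$$
We have $Q/\big((1-Qy)(1-Q/y)\big)=y/\big((z^2-1)(1-w^2)\big)$. Comparing with (1.1) gives
$$\mathbb H_m=-y\,G_m(L).\tag{6.2}$$

We now let $L$ tend to $\omega_C$; compare [dCM], where the curve varies. Splitting off the trace gives $N_m(L)=N_m^0(L)\times H^0(L)$, compatibly with $h$.

Let $\mathcal T$ be a small ball about $\omega_C$ in $\mathrm{Pic}^{2g-2}C$. The spaces $N_m^0(L)$ form a smooth family over $\mathcal T$. Indeed, the obstruction space is dual to the space of trace-free maps $G\to G\otimes L'$. This vanishes unless $L'$ is a non-trivial $m$-torsion point.

The Hitchin map of this family is projective onto the vector bundle $\bigoplus_{k=2}^mH^0(L^k)$ over $\mathcal T$. By the decomposition theorem, $Rh_*\mathbb Q$ is the sum of its shifted perverse cohomology sheaves. By smoothness over $\mathcal T$, these sheaves are non-characteristic for the fibres over $\mathcal T$. They therefore restrict, with a shift, to the perverse cohomology sheaves for each $L$.

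The fixed locus of the scaling action on the family is smooth and proper over $\mathcal T$, and its attracting sets are affine bundles. So the compactly supported direct image of $\mathbb Q$ to $\mathcal T$ is locally constant. The same then holds for each of its direct summands. Hence the analogue of $G_m$ for $N_m^0(L)$ does not depend on $L\in\mathcal T$.

Since $h^0(\omega_C)=h^0(L)+1$, we get $G_m(\omega_C)=-y\,G_m(L)$. By (6.2), $\mathbb H_m=G_m(\omega_C)$.

The space $N_m(\omega_C)$ has dimension $e_m$. By Verdier duality, $H^i_c(\mathsf G_j(\omega_C))$ is dual to $\mathrm{Gr}^P_pH^k(N_m(\omega_C))$, where $p=e_m/2-j$ and $k=e_m-i-j$. Therefore
$$\mathbb H_m(z,w)=w^{e_m}\sum_{p,k}\dim\mathrm{Gr}^P_pH^k(N_m(\omega_C))\;z^{2p}(-zw)^{-k}.$$

Our Higgs bundles have degree congruent to $1$ modulo $m$, so non-abelian Hodge theory identifies $N_m(\omega_C)$ with $\mathcal M_m$. The $P=W$ theorem [MS2, HMMS] states that $P_p=W_{2p}=W_{2p+1}$ under this identification. Setting $z=\sqrt q$ and $w=-1/(t\sqrt q)$ completes the proof. ∎
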